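\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\epsilon{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\jun}{jun}
\DeclareMathOperator{\Inf}{Inf}

\title{A Counterexample to Gy\'{a}rf\'{a}s' Path-Colour Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gy\'{a}rf\'{a}s conjectured in 1997 that the graphs in which every path spans a $3$-colourable subgraph have bounded chromatic number. Erd\H{o}s and Hajnal had earlier asked whether large chromatic number forces an odd cycle whose vertices span a subgraph of large chromatic number. Cameron and Clow constructed graphs of chromatic number at least $\lfloor \frac{3r}{2}\rfloor-1$ in which every path spans an $r$-colourable subgraph.

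We construct graphs of arbitrarily large chromatic number in which every path spans a $3$-colourable subgraph. This disproves the conjecture of Gy\'{a}rf\'{a}s and answers the question of Erd\H{o}s and Hajnal in the negative. The number $3$ is best possible. More generally, for any fixed $g$ and $\Delta$, we can require that every connected subgraph of maximum degree at most $\Delta$ spans a graph with a homomorphism to the cycle $C_{2g+1}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For a subgraph $S$ of a graph $G$, we write $G[S]$ for the subgraph induced by $V(S)$, and we say that $S$ \emph{spans} $G[S]$. Following Cameron and Clow \cite{CC}, we let $r(G)$ be the largest value of $\chi(G[P])$ over all paths $P$ in $G$. Thus $r(G)\le \chi(G)$. If $r(G)\le 2$, then $G$ has no odd cycle and equality holds. The first case in which it is unclear whether $r(G)$ controls $\chi(G)$ is therefore $r(G)=3$. It is the subject of the following conjecture, made by Gy\'{a}rf\'{a}s in \cite{Gy97} and raised again in \cite{Gy23}.

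\begin{conjecture}[Gy\'{a}rf\'{a}s]\label{conj}
The graphs $G$ with $r(G)\le 3$ have bounded chromatic number.
\end{conjecture}

Gy\'{a}rf\'{a}s suggested that four colours might always be enough. The conjecture arose from a problem of Erd\H{o}s and Hajnal, which is recorded in \cite{Gy97} and is Problem~640 in Bloom's catalogue \cite{Bloom}. The vertex set of a cycle is also the vertex set of a path, so a positive answer would imply Conjecture~\ref{conj}.

\begin{problem}[Erd\H{o}s and Hajnal]\label{prob}
Does there exist a function $f$ such that $\chi(G)\le f(r)$ whenever all odd cycles of $G$ span $r$-colourable subgraphs?
\end{problem}

Randerath and Schiermeyer \cite{RS} showed that $\chi(G)\le r(G)\log_{8/7}(n)$ for graphs of order $n\ge2$. In the other direction, Cameron and Clow \cite{CC} found for each $r$ a graph with $r(G)\le r$ and $\chi(G)\ge\lfloor\frac{3r}{2}\rfloor-1$, and they conjectured that $\chi(G)/r(G)$ is unbounded. Chen \cite{Chen} then studied the odd cycle problem in terms of the order of the graph, obtaining an additive gap of $n^{1/6-o(1)}$ on $n$ vertices. In the graphs achieving this gap, the ratio of the two parameters tends to $1$. We know of no earlier construction in which the ratio is unbounded.

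\subsection{Our Results}

We show that Conjecture~\ref{conj} is false.

\begin{theorem}\label{thm:main}
For every positive integer $k$, there is a graph $G$ with
\[
r(G)\le 3\qquad\text{and}\qquad \chi(G)>k.
\]
\end{theorem}

Hence Problem~\ref{prob} has a negative answer, already for $r=3$, and the ratio $\chi(G)/r(G)$ is unbounded. We can also say exactly which pairs of values occur. Delete vertices one at a time from the graph in Theorem~\ref{thm:main} until its chromatic number is $k$, and then add a disjoint copy of $K_r$. This gives the following.

\begin{corollary}
For all integers $k\ge r\ge 3$, there is a graph $G$ with $r(G)=r$ and $\chi(G)=k$.
\end{corollary}

Theorem~\ref{thm:main} is the case $g=1$, $\Delta=2$ of the next statement, which is the one we prove.

\begin{theorem}\label{thm:general}
For all positive integers $k$, $g$ and $\Delta$, there is a graph $G$ with $\chi(G)>k$ such that $G[S]$ has a homomorphism to $C_{2g+1}$ for every connected subgraph $S$ of maximum degree at most $\Delta$.
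\end{theorem}

Cameron and Clow also conjectured that there is a graph $H$ containing a cycle for which the chromatic number of $H$-free graphs is bounded by a function of $r(G)$. When $\Delta\ge2$, the graphs in Theorem~\ref{thm:general} have no odd cycle of length less than $2g+1$. So any such $H$ must be bipartite.

\begin{corollary}\label{cor:H}
If $H$ is not bipartite, then there are $H$-free graphs $G$ with $r(G)=3$ and arbitrarily large chromatic number.
\end{corollary}

The idea of the construction is as follows. The vertices of $G$ are arranged on the nodes of a rooted tree, and edges only join comparable nodes. Each point of a large set $\Omega$ proposes a $3$-colouring of $G$. Each step down the tree forbids a small fraction of $\Omega$, and a point colours a branch properly if it is not forbidden on that branch. A path of $G$ can visit only a few branches, so some point colours all of them. On the other hand, any $k$-colouring of $G$ can be decoded into short lists of points, and some list from high in the tree must agree with a list from lower down. We obtain a contradiction by following a branch that forbids the points on which the earlier lists rely.

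Several ingredients come from earlier work. Joining nearly antipodal points is the idea behind the Borsuk graphs of Erd\H{o}s and Hajnal \cite{EH}. Chen \cite{Chen} uses, with a single level, the observation that a cycle visits too few pieces to exclude every member of a large family of colourings. Our main debt is to OpenAI's recent proof \cite{OAI} that it is NP-hard to find large independent sets in $3$-colourable graphs. From that paper we take the use of circle-valued functions as vertices, the passage from colour classes to odd Lipschitz functions, and the two applications of Austin's theorem in Section~\ref{sec:lists}. In particular, Lemma~\ref{lem:influence}, the lists obtained from weighted sums of random functions, and the absorption of a shift by a summand of weight $1$ are adapted from \cite{OAI}. We use the topological Radon theorem and Ramsey's theorem in place of the alignment argument of that paper. The covering families in Section~\ref{sec:global} are inspired by the combinatorial gap theorem of Barto and Kozik \cite{BK}. No result of these four papers is assumed.

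We define the graph $G$ in Section~\ref{sec:construction}. Section~\ref{sec:lists} extracts lists of points from a $k$-colouring, and Section~\ref{sec:global} uses them to prove $\chi(G)>k$. Section~\ref{sec:paths} colours the subgraphs spanned by connected subgraphs of bounded degree; it depends only on Section~\ref{sec:construction}. We close with open problems in Section~\ref{sec:future}.

\subsection{Notation and preliminaries}

Graphs are finite and simple, and $H$-free means having no induced subgraph isomorphic to $H$. We write $[n]=\{1,\dots,n\}$. Let $\T=\R/\mathbb{Z}$, and for $u\in\T$ let $\|u\|_{\T}$ be the distance from $u$ to $0$. The \emph{antipode} of a $\T$-valued function $x$ is $\bar x=x+\frac12$. The \emph{support} of a vector is the set of indices of its nonzero entries.

For a finite set $B$, the cube $[0,1]^B$ carries the uniform probability measure and the $\ell_\infty$ metric. The space $\R^k$ carries the $\ell_1$ norm. Lipschitz constants refer to these choices.

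Apart from Ramsey's theorem, we rely on two results. The first is obtained by applying Theorem~1.1 of \cite{Austin}, for the space $[0,1]$ and with error $\delta/k$, to each of the $k$ components of $f$.

\begin{theorem}[Austin \cite{Austin}]\label{thm:junta}
Fix $k$. For all $L,\delta>0$ there is a positive integer $\jun(L,\delta)$ with the following property. For every finite set $B$ and every $L$-Lipschitz map $f:[0,1]^B\to\R^k$, there is a measurable map $f^*:[0,1]^B\to\R^k$ that depends on at most $\jun(L,\delta)$ coordinates and satisfies $\E\|f-f^*\|_1\le\delta$.
\end{theorem}

It is essential for us that $\jun(L,\delta)$ does not depend on $B$.

\begin{theorem}[Topological Radon theorem, Bajm\'{o}czy and B\'{a}r\'{a}ny \cite{BB}]\label{thm:radon}
For every continuous map from a simplex with $e+2$ vertices to $\R^e$, there are two points that lie in disjoint faces and have the same image.
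\end{theorem}

We also use McShane's formula \cite{McShane}: an $L$-Lipschitz real function $f$ on a nonempty subset $Y$ of a pseudometric space has the $L$-Lipschitz extension $x\mapsto\inf_{y\in Y}(f(y)+L\dist(x,y))$.

\section{Constructing $G$}\label{sec:construction}

Fix positive integers $k$, $g$ and $\Delta$ for the remainder of the paper. We choose the constants first, then the set $\Omega$, and finally the graph.

The first group of constants is used in Section~\ref{sec:lists}. Let
\[
\eta=\frac1{4g+2},\qquad \lambda=\frac{2^{k+2}k}{\eta},\qquad \tau=\frac{1}{2\jun(\lambda,1/4)},\qquad D=\jun(\lambda,\tau/4),\qquad s=2D+1,
\]
\[
m=\Big\lceil\frac{8\lambda s}{\tau}\Big\rceil,\qquad \epsilon=\frac{\tau}{16(m+1)^s},\qquad d=m^s\jun(s\lambda,\epsilon).
\]
By Ramsey's theorem, choose $R$ so that every colouring of the $s$-subsets of $[R]$ with $4^sd^2$ colours has a homogeneous set of size $4s$.

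The second group is used in Sections~\ref{sec:global} and~\ref{sec:paths}. Let
\[
h=R(R+d+1),\qquad N=2^h,\qquad n=d\,2^N,\qquad c=2^{n^2},\qquad q_0=Nn^2,\qquad p_0=sc^hq_0,
\]
and for $j=1,\dots,N-1$ in turn, let
\begin{equation}\label{eq:parameters}
T_j=2\sum_{i=0}^{j-1}(p_i+1),\qquad L_j=(2T_j)^{n^2},\qquad q_j=2^{2nT_jL_j}q_{j-1},\qquad p_j=sc^hq_j.
\end{equation}
The sequences $(p_j)$ and $(q_j)$ are increasing. The last constant is a large integer $M$, specified below. None of the preceding constants depends on $M$.

Next, let
\[
\Omega=[M]^{T_1}\times\dots\times[M]^{T_{N-1}}.
\]
For a point $z\in\Omega$, we call $z^j\in[M]^{T_j}$ its $j$th \emph{block}, and we write $z^j(i)$ for the $i$th coordinate of this block. A \emph{threshold} is a triple $(j,i,v)$ with $j\in[N-1]$, $i\in[T_j]$ and $v\in\{0,\dots,M\}$. It \emph{separates} the points with $z^j(i)\le v$ from those with $z^j(i)>v$. For a set $U$ of thresholds, write $z\equiv_U z'$ if no member of $U$ separates $z$ from $z'$. The equivalence classes are the \emph{cells} of $U$. There are at most $2^{|U|}$ of them, and $U[z]$ denotes the one containing $z$.

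For $0\le j\le N-1$, let $\cX_j$ be the set of functions $x:\Omega\to\T$ that are constant on the cells of some set of at most $p_j$ thresholds. Thus $\cX_0\subseteq\dots\subseteq\cX_{N-1}$, and each $\cX_j$ is closed under taking antipodes. Let $X_j$ consist of the functions in $\cX_j$ whose values are all multiples of $\eta/2=1/(8g+4)$. Then
\[
|X_j|\le\Big(1+(M+1)\sum_{i=1}^{N-1}T_i\Big)^{p_j}(8g+4)^{2^{p_j}},
\]
and the right side is a polynomial in $M$ of degree $p_j$. We may therefore fix $M$ so large that
\begin{equation}\label{eq:M}
\Delta|X_j|\le M^{p_j+1}\quad(0\le j\le N-1)\qquad\text{and}\qquad L_j<M\quad(1\le j\le N-1).
\end{equation}

A \emph{node} of \emph{depth} $j$, where $0\le j\le N-1$, is a sequence $\nu=(K_1,\dots,K_j)$ of sets $K_i\subseteq[M]^{T_i}$ with $|K_i|\le L_i$. We write $|\nu|=j$, and $\nu\preceq\mu$ if $\nu$ is an initial segment of $\mu$, possibly equal to $\mu$. The nodes form a tree whose root is the empty sequence. Let
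\[
\Omega_\nu=\{z\in\Omega: z^i\notin K_i\text{ for all }i\in[j]\}.
\]
This set is nonempty by \eqref{eq:M}. It defines a pseudometric on functions $\Omega\to\T$, namely
\[
\dist_\nu(x,y)=\max_{z\in\Omega_\nu}\|x(z)-y(z)\|_{\T}.
\]

The vertices of $G$ are the pairs $(\nu,x)$, where $\nu$ is a node and $x\in X_{|\nu|}$. Vertices at incomparable nodes are never adjacent. For $\nu\preceq\mu$,
\[
(\nu,x)\text{ is adjacent to }(\mu,y)\quad\text{if and only if}\quad \dist_\mu(x,\bar y)\le\eta.
\]
Since $\dist_\mu(x,\bar y)=\dist_\mu(y,\bar x)$ and $\dist_\mu(x,\bar x)=\frac12>\eta$, this defines a finite simple graph.

We record that moving down the tree does not change the distances between functions that are already present.

\begin{lemma}\label{lem:isometry}
If $\nu\preceq\mu$ and $x,y\in\cX_{|\nu|}$, then $\dist_\mu(x,y)=\dist_\nu(x,y)$.
\end{lemma}

\begin{proof}
It is enough to treat the case where $|\nu|=j$ and $\mu$ is obtained by appending one set $K$ to $\nu$. As $\Omega_\mu\subseteq\Omega_\nu$, we have $\dist_\mu(x,y)\le\dist_\nu(x,y)$. Both $x$ and $y$ are constant on the cells of a set $U$ with $|U|\le 2p_j<T_{j+1}$. Hence some coordinate of block $j+1$ occurs in no threshold of $U$. Given $z\in\Omega_\nu$, varying this coordinate produces $M$ points of $\Omega_\nu\cap U[z]$. At most $|K|<M$ of them lie outside $\Omega_\mu$. So some $z'\in\Omega_\mu$ has $x(z')=x(z)$ and $y(z')=y(z)$, which gives the reverse inequality.
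\end{proof}

\section{From Colourings of $G$ to Lists of Points}\label{sec:lists}

In this section and the next, we assume that $G$ has a proper colouring with colour set $[k]$, and we fix one. The assumption is refuted in Theorem~\ref{thm:chi}.

We first replace the colouring by a Lipschitz map at each node. The distances to the colour classes change as we descend the tree and meet new vertices, so some care is needed to make these maps agree with one another.

\begin{lemma}\label{lem:F}
There are maps $F_\nu:\cX_{|\nu|}\to\R^k$, one for each node $\nu$, such that
\begin{enumerate}
\item $F_\nu$ is $\lambda$-Lipschitz with respect to $\dist_\nu$,
\item $F_\nu(\bar x)=-F_\nu(x)$ and $\|F_\nu(x)\|_1=1$ for all $x\in\cX_{|\nu|}$, and
\item $F_\mu$ extends $F_\nu$ whenever $\nu\preceq\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a node $\nu$, a colour $i$ and $x\in\cX_{|\nu|}$, let $\rho_i^\nu(x)$ be the minimum of $\dist_\nu(x,y)$ over all vertices $(\nu',y)$ of colour $i$ with $\nu'\preceq\nu$. Let
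\[
\psi_i^\nu(x)=\max\{0,\,2-4\rho_i^\nu(x)/\eta\},
\]
with $\psi_i^\nu=0$ if there is no such vertex. This function is $(4/\eta)$-Lipschitz. If $\nu\preceq\mu$, then $\psi_i^\mu\ge\psi_i^\nu$ on $\cX_{|\nu|}$. Rounding the values of $x$ gives a member of $X_{|\nu|}$ within distance $\eta/4$ of $x$, so $\sum_i\psi_i^\nu(x)\ge1$.

Moreover, $\psi_i^\nu(x)$ and $\psi_i^\nu(\bar x)$ are never both positive. Otherwise the triangle inequality gives vertices $(\nu_1,y_1)$ and $(\nu_2,y_2)$ of colour $i$ with $\nu_1\preceq\nu_2\preceq\nu$ and $\dist_\nu(y_1,\bar y_2)<\eta$. These vertices are adjacent by Lemma~\ref{lem:isometry}.

\medskip
\noindent\underline{Claim:} Let $\lambda_i=2^{i+1}k/\eta$. There are $\lambda_i$-Lipschitz functions $f_i^\nu$ on $(\cX_{|\nu|},\dist_\nu)$, for all $i\in[k]$ and all nodes $\nu$, such that $0\le f_i^\nu\le\psi_i^\nu$, $\sum_if_i^\nu=1$, and $f_i^\mu$ extends $f_i^\nu$ whenever $\nu\preceq\mu$.
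\medskip

We handle the colours in order, maintaining at every node the inequalities
\begin{equation}\label{eq:remainder}
0\le e_i^\nu\le\sum_{l>i}\psi_l^\nu,\qquad\text{where } e_i^\nu=1-\sum_{l\le i}f_l^\nu.
\end{equation}
They hold for $i=0$. Suppose the colours before $i$ have been handled at all nodes, and put
\[
a^\nu=\max\Big\{0,\ e_{i-1}^\nu-\sum_{l>i}\psi_l^\nu\Big\},\qquad b^\nu=\min\{e_{i-1}^\nu,\ \psi_i^\nu\}.
\]
Then $a^\nu\le b^\nu$ by \eqref{eq:remainder} for $i-1$. Both functions have Lipschitz constant at most $\sum_{l<i}\lambda_l+4k/\eta=\lambda_i$. If $\mu$ is a child of $\nu$, then $e_{i-1}^\mu$ extends $e_{i-1}^\nu$, and so
\begin{equation}\label{eq:widen}
a^\mu\le a^\nu\le b^\nu\le b^\mu\qquad\text{on }\cX_{|\nu|}.
\end{equation}

We choose $f_i^\nu$ between $a^\nu$ and $b^\nu$ by working down the tree. At the root, take $f_i^\nu=a^\nu$. Suppose $f_i^\nu$ has been chosen and $\mu$ is a child of $\nu$. By Lemma~\ref{lem:isometry}, $f_i^\nu$ is $\lambda_i$-Lipschitz for $\dist_\mu$, so it has a $\lambda_i$-Lipschitz extension $f$ to $\cX_{|\mu|}$. Let
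\[
f_i^\mu=\max\{a^\mu,\min\{f,b^\mu\}\}.
\]
This function is $\lambda_i$-Lipschitz and lies between $a^\mu$ and $b^\mu$. It extends $f_i^\nu$ by \eqref{eq:widen}.

The bounds $a^\nu\le f_i^\nu\le b^\nu$ give both $0\le f_i^\nu\le\psi_i^\nu$ and \eqref{eq:remainder} for $i$. For $i=k$, \eqref{eq:remainder} says that $\sum_if_i^\nu=1$.
\hfill$\diamond$
\medskip

Let the $i$th component of $F_\nu(x)$ be $\frac12(f_i^\nu(x)-f_i^\nu(\bar x))$. Then (3) holds, and (1) holds because $\sum_i\lambda_i\le\lambda$. For each $i$, at least one of $f_i^\nu(x)$ and $f_i^\nu(\bar x)$ is zero. Hence $\|F_\nu(x)\|_1=\frac12\sum_i(f_i^\nu(x)+f_i^\nu(\bar x))=1$, and (2) follows.
\end{proof}

For $f:[0,1]^B\to\R^k$ and $b\in B$, define the \emph{influence} of $b$ by
\[
\Inf_b(f)=\E\|f(\phi)-f(\phi')\|_1,
\]
where $\phi$ is uniform and $\phi'$ is obtained from $\phi$ by resampling coordinate $b$. By the triangle inequality,
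\begin{equation}\label{eq:inf}
\Inf_b(f)\le2\,\E\|f-f^*\|_1\qquad\text{whenever $f^*$ does not depend on coordinate $b$.}
\end{equation}
The next lemma is a vector-valued form of a lemma in \cite{OAI}.

\begin{lemma}\label{lem:influence}
Let $f:[0,1]^B\to\R^k$ be $\lambda$-Lipschitz, with $\E f=0$ and $\|f(\phi)\|_1=1$ for all $\phi$. Then the number of $b\in B$ with $\Inf_b(f)>\tau/2$ is at least $1$ and at most $D$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{eq:inf} and Theorem~\ref{thm:junta} with $\delta=\tau/4$.

For the lower bound, apply Theorem~\ref{thm:junta} with $\delta=1/4$. The approximating map depends on a set $Y$ of at most $1/(2\tau)$ coordinates. Let $\phi$ and $\phi'$ be independent and uniform, and let $\phi''$ agree with $\phi'$ on $Y$ and with $\phi$ elsewhere. Then $\E\|f(\phi'')-f(\phi')\|_1\le\frac12$. Changing one coordinate at a time shows that $\E\|f(\phi)-f(\phi'')\|_1\le\sum_{b\in Y}\Inf_b(f)$. By Jensen's inequality,
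\[
1=\E\|f(\phi)-\E f\|_1\le\E\|f(\phi)-f(\phi')\|_1\le\frac12+\sum_{b\in Y}\Inf_b(f).
\]
So some $b\in Y$ has influence at least $\tau$.
\end{proof}

We can now define the lists. A \emph{probe} is a pair $(\nu,U)$, where $\nu$ is a node and $U$ is a set of at most $c^hq_{|\nu|}=p_{|\nu|}/s$ thresholds. A \emph{chain} of length $\ell\ge1$ is a sequence of probes
\[
Q=\big((\nu_1,U_1),\dots,(\nu_\ell,U_\ell)\big)\qquad\text{with }\nu_1\preceq\dots\preceq\nu_\ell.
\]
Its \emph{core} is $U_1\cap\dots\cap U_\ell$. For nonempty $I\subseteq[\ell]$, the subsequence indexed by $I$ is again a chain, denoted $Q_I$.

Suppose $\ell\le s$. Let $\theta$ be a vector with one entry $\theta_{i,A}\in[0,1]$ for each $i\in[\ell]$ and each cell $A$ of $U_i$. For $t\in[0,1]^\ell$, define $y_{t,\theta}:\Omega\to\T$ by
\begin{equation}\label{eq:y}
y_{t,\theta}(z)=\sum_{i=1}^{\ell}t_i\,\theta_{i,U_i[z]}\pmod 1.
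\end{equation}
This function is constant on the cells of $U_1\cup\dots\cup U_\ell$, so it belongs to $\cX_{|\nu_\ell|}$. For fixed $t$, the map $\theta\mapsto F_{\nu_\ell}(y_{t,\theta})$ is $s\lambda$-Lipschitz. It depends only on the coordinates $(i,A)$ for which $A$ meets $\Omega_{\nu_\ell}$. By Theorem~\ref{thm:junta}, it can be approximated with mean error at most $\epsilon$ by a function of at most $\jun(s\lambda,\epsilon)$ of these coordinates.

Fix such an approximation for each $t\in\{\frac1m,\frac2m,\dots,1\}^\ell$. For each coordinate $(i,A)$ used by any of them, choose a point of $A\cap\Omega_{\nu_\ell}$. At most $d$ points are chosen. We order them and pad with arbitrary points of $\Omega_{\nu_\ell}$, allowing repetitions, to obtain the \emph{list}
\[
\Lambda(Q)\in(\Omega_{\nu_\ell})^d.
\]
These choices are made once and for all, for every chain of length at most $s$.

The following lemma shows that lists obtained from disjoint parts of a chain cannot all disagree.

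\begin{lemma}\label{lem:disjoint}
Let $Q$ be a chain of length $s$, and let $W$ be a subset of its core. There are disjoint nonempty sets $I,J\subseteq[s]$ such that some cell of $W$ contains both an entry of $\Lambda(Q_I)$ and an entry of $\Lambda(Q_J)$.
\end{lemma}

\begin{proof}
Write $Q=((\nu_1,U_1),\dots,(\nu_s,U_s))$ and $F=F_{\nu_s}$, and let $B$ be the set of cells of $W$. For $\phi\in[0,1]^B$, define $\hat\phi:\Omega\to\T$ by $\hat\phi(z)=\phi_{W[z]}\pmod 1$. Let
\[
\Sigma=\{t\in[0,1]^s:\max_it_i=1\},
\]
and let $\Sigma_m$ consist of the members of $\Sigma$ whose entries are multiples of $1/m$. For $t\in\Sigma$ and $\theta$ as in \eqref{eq:y}, define
\[
f_{t,\theta}:[0,1]^B\to\R^k,\qquad f_{t,\theta}(\phi)=F(y_{t,\theta}+\hat\phi).
\]
The argument of $F$ lies in $\cX_{|\nu_s|}$, since $W$ is contained in the core. Adding $\frac12$ modulo $1$ to every coordinate of $\phi$ preserves the uniform measure and negates $f_{t,\theta}$, so $\E f_{t,\theta}=0$. By Lemma~\ref{lem:F}, each $f_{t,\theta}$ therefore satisfies the hypotheses of Lemma~\ref{lem:influence}. Also $\dist_{\nu_s}(y_{t,\theta},y_{t',\theta})\le\|t-t'\|_1$, which gives
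\begin{equation}\label{eq:continuity}
|\Inf_b(f_{t,\theta})-\Inf_b(f_{t',\theta})|\le2\lambda\|t-t'\|_1.
\end{equation}
For $t\in\Sigma_m$ with support $I$, let $B_t$ be the set of cells of $W$ that contain an entry of $\Lambda(Q_I)$.

\medskip
\noindent\underline{Claim:} There is a $\theta$ such that $\Inf_b(f_{t,\theta})\le\tau/4$ for all $t\in\Sigma_m$ and all $b\in B\setminus B_t$.
\medskip

Fix $t\in\Sigma_m$ with support $I$. Since $F$ extends $F_{\nu_{\max I}}$, the map $\theta\mapsto F(y_{t,\theta})$ is one of those approximated in the definition of $\Lambda(Q_I)$. Let $f^*$ be the approximation chosen there.

Choose $i$ with $t_i=1$. As $W\subseteq U_i$, each cell $A$ of $U_i$ lies in a unique cell $b(A)$ of $W$. Let $\theta^\phi$ be obtained from $\theta$ by replacing, for this $i$ and each $A$, the entry $\theta_{i,A}$ with the fractional part of $\theta_{i,A}+\phi_{b(A)}$. Then $y_{t,\theta^\phi}=y_{t,\theta}+\hat\phi$. For every fixed $\phi$, if $\theta$ is uniform then so is $\theta^\phi$. Hence
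\[
\E_\theta\,\E_\phi\|f_{t,\theta}(\phi)-f^*(\theta^\phi)\|_1\le\epsilon.
\]
By Markov's inequality, the inner expectation exceeds $\tau/8$ with probability at most $8\epsilon/\tau=\frac12(m+1)^{-s}$. Since $|\Sigma_m|\le(m+1)^s$, there is a $\theta$ for which it is at most $\tau/8$ for all $t\in\Sigma_m$ simultaneously.

If $f^*$ uses the coordinate $(i,A)$, then $A$ contains an entry of $\Lambda(Q_I)$, and so $b(A)\in B_t$. Thus $\phi\mapsto f^*(\theta^\phi)$ depends only on the coordinates in $B_t$. The claim now follows from \eqref{eq:inf}.
\hfill$\diamond$
\medskip

Fix this $\theta$, and for $t\in\Sigma$ let $w_b(t)=\max\{0,\Inf_b(f_{t,\theta})-\tau/2\}$. These weights are continuous in $t$ by \eqref{eq:continuity}. For each $t$, between $1$ and $D$ of them are positive, by Lemma~\ref{lem:influence}. Choose points $\gamma_b\in\R^{2D-1}$, for $b\in B$, so that any $2D$ or fewer are affinely independent. Define a continuous map $\Phi:\Sigma\to\R^{2D-1}$ by
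\[
\Phi(t)=\frac{\sum_bw_b(t)\gamma_b}{\sum_bw_b(t)}.
\]
The map $t\mapsto t/\|t\|_1$ is a support-preserving homeomorphism from $\Sigma$ to the simplex with $s=2D+1$ vertices. By Theorem~\ref{thm:radon}, there are $t,t'\in\Sigma$ with disjoint supports and $\Phi(t)=\Phi(t')$. Some $b\in B$ must have both $w_b(t)>0$ and $w_b(t')>0$, since otherwise this equation is an affine dependence among at most $2D$ of the chosen points.

Round the entries of $t$ and $t'$ down to multiples of $1/m$, obtaining $u,u'\in\Sigma_m$. Their supports $I$ and $J$ are disjoint and nonempty. By \eqref{eq:continuity}, rounding changes each influence by at most $2\lambda s/m\le\tau/4$. So $\Inf_b(f_{u,\theta})$ and $\Inf_b(f_{u',\theta})$ both exceed $\tau/4$. By the claim, $b\in B_u\cap B_{u'}$.
\end{proof}

The sets $I$ and $J$ in Lemma~\ref{lem:disjoint} may interleave. In a longer chain, we can make one of them precede the other.

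\begin{lemma}\label{lem:ordered}
Let $Q$ be a chain of length $R$, and let $W$ be a subset of its core. There are nonempty sets $I,J\subseteq[R]$, each of size at most $s$, such that $\max I<\min J$ and some cell of $W$ contains both an entry of $\Lambda(Q_I)$ and an entry of $\Lambda(Q_J)$.
\end{lemma}

\begin{proof}
For each subchain $Q'$ of length $s$, Lemma~\ref{lem:disjoint} gives disjoint nonempty sets $I_0,J_0\subseteq[s]$ and $a,b\in[d]$ such that entry $a$ of $\Lambda(Q'_{I_0})$ and entry $b$ of $\Lambda(Q'_{J_0})$ lie in the same cell of $W$. Colour the index set of $Q'$ by one such quadruple $(I_0,J_0,a,b)$. By the choice of $R$, we may pass to a subchain of length $4s$ in which all $s$-subsets have the same colour $(I_0,J_0,a,b)$. We call this subchain $Q$ and index it by $[4s]$.

For $0\le e\le2s$, let $I_e'=\{e+2i:i\in I_0\}$ and $J_e'=\{e+2i:i\in J_0\}$. Let $A_e$ be the cell of $W$ containing entry $a$ of $\Lambda(Q_{I'_e})$. For $e<2s$, consider the set $\{e+2,e+4,\dots,e+2s\}$. Its colour shows that $A_e$ contains entry $b$ of $\Lambda(Q_{J'_e})$. Now add $1$ to the elements of this set that lie in $I'_e$. The order of the elements is unchanged, so the colour of the new set shows that $A_{e+1}$ contains the same entry. Hence $A_0=A_1=\dots=A_{2s}$, and we may take $I=I'_0$ and $J=I'_{2s}$.
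\end{proof}

\section{Colouring $G$}\label{sec:global}

We now use the branching of the tree to contradict Lemma~\ref{lem:ordered}.

A \emph{label} of a chain $Q$ is an entry of a list $\Lambda(Q_I)$ with $1\le|I|\le s$. A chain of length at most $N$ has at most $n=d\,2^N$ labels. We enumerate them as $\alpha_1(Q),\dots,\alpha_n(Q)$, with repetitions if necessary.

Let $W$ be any set of thresholds. For chains whose length is a power of $2$, we define the property of being \emph{$W$-split} recursively. Every chain of length $1$ is $W$-split. A longer chain is $W$-split if both of its halves are $W$-split and no cell of $W$ contains both a label of the first half and a label of the second half. A $W$-split chain is also $W'$-split for every $W'\supseteq W$.

\begin{lemma}\label{lem:nosplit}
No $W$-split chain of length $N$ has $W$ contained in its core.
\end{lemma}

\begin{proof}
Suppose $Q^0$ is such a chain. For $a=1,\dots,R$, we choose a probe $P_a$ and a $W$-split chain $Q^a$ of length $2^{h-a(R+d+1)}$ as follows.

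Let $P_a$ be the first probe of $Q^{a-1}$. Mark the cells of $W$ that contain a label of the chain $(P_1,\dots,P_a)$. There are at most $d\,2^R<2^{R+d}$ marked cells. Say that a chain \emph{uses} a cell if the cell contains one of its labels. The two halves of a $W$-split chain use disjoint sets of cells, so one of them uses at most half as many marked cells as the whole chain. Start with the second half of $Q^{a-1}$, and pass to such a half $R+d$ times. The resulting chain $Q^a$ uses no marked cell.

Now $P=(P_1,\dots,P_R)$ is a chain whose core contains $W$. Let $I,J\subseteq[R]$ be nonempty sets of size at most $s$ with $a=\max I<\min J$. The entries of $\Lambda(P_I)$ lie in cells marked at step $a$. The entries of $\Lambda(P_J)$ do not, because $P_J$ is a subchain of $Q^a$. This contradicts Lemma~\ref{lem:ordered}.
\end{proof}

To construct such a chain nonetheless, we keep many chains available until $W$ is known. For a positive integer $q$, call a family of chains \emph{$q$-covering} if every set of at most $q$ thresholds is contained in the core of some member. Such a family is nonempty.

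\begin{lemma}\label{lem:partition}
If an $aq$-covering family is partitioned into at most $a$ classes, then some class is $q$-covering.
\end{lemma}

\begin{proof}
Otherwise, choose for each class a set of at most $q$ thresholds contained in the core of none of its members. The union of these sets has size at most $aq$ and is contained in the core of no member of the family.
\end{proof}

For $K\subseteq[M]^{T_j}$, let
\[
Z_j(K)=\big\{(j,i,u(i)-1),\ (j,i,u(i)): u\in K,\ i\in[T_j]\big\},
\]
so that $|Z_j(K)|\le2T_j|K|$. The next lemma tells us which set $K$ to forbid when we step down the tree. The bound on $|K|$ is independent of $M$, and the bound on $|W|$ is independent of $T_j$.

\begin{lemma}\label{lem:trap}
Let $j\in[N-1]$, $\ell\ge0$ and $q\ge1$ be integers. Let $\cA$ be a $2^\ell q$-covering family, and let $\beta_1,\dots,\beta_\ell:\cA\to\Omega$ be arbitrary maps. There is a set $K\subseteq[M]^{T_j}$ with $|K|<(2T_j)^\ell$ that has the following property. For all $z_1,\dots,z_\ell\in\Omega$ whose $j$th blocks lie outside $K$, there is a set $W\subseteq Z_j(K)$ with $|W|\le\ell$ such that
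\[
\{Q\in\cA:\beta_a(Q)\not\equiv_Wz_a\text{ for all }a\in[\ell]\}
\]
is $q$-covering.
\end{lemma}

\begin{proof}
We use induction on $\ell$. For $\ell=0$, take $K=W=\emptyset$.

Let $\ell\ge1$. For $i\in[T_j]$, let $u(i)$ be the least $v\in[M]$ for which $\{Q\in\cA:\beta_\ell(Q)^j(i)\le v\}$ is $2^{\ell-1}q$-covering. This exists, since $v=M$ gives all of $\cA$. Put
\[
\cA_i^-=\{Q\in\cA:\beta_\ell(Q)^j(i)\le u(i)\},\qquad \cA_i^+=\{Q\in\cA:\beta_\ell(Q)^j(i)\ge u(i)\}.
\]
Then $\cA_i^-$ is $2^{\ell-1}q$-covering. The family $\cA\setminus\cA_i^+$ is not, either by the minimality of $u(i)$ or because it is empty. So $\cA_i^+$ is $2^{\ell-1}q$-covering by Lemma~\ref{lem:partition}.

Apply the induction hypothesis to each of these $2T_j$ families, with the maps $\beta_1,\dots,\beta_{\ell-1}$. Let $K$ be the union of the resulting sets together with the single vector $u=(u(1),\dots,u(T_j))$. Then
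\[
|K|\le1+2T_j\big((2T_j)^{\ell-1}-1\big)<(2T_j)^\ell.
\]

Suppose the $j$th blocks of $z_1,\dots,z_\ell$ lie outside $K$. Then $z_\ell^j(i)\ne u(i)$ for some $i$. If $z_\ell^j(i)>u(i)$, the threshold $(j,i,u(i))$ separates $z_\ell$ from $\beta_\ell(Q)$ for every $Q\in\cA_i^-$. If $z_\ell^j(i)<u(i)$, the threshold $(j,i,u(i)-1)$ does so for every $Q\in\cA_i^+$. In either case, add this threshold to the set that the induction hypothesis provides for the corresponding family and the points $z_1,\dots,z_{\ell-1}$. This gives the required set $W$.
\end{proof}

\begin{lemma}\label{lem:build}
Let $0\le e\le h$, and let $\nu$ be a node of depth $j$ with $j+2^e\le N$. There are a node $\mu\succeq\nu$ of depth $j+2^e-1$, a set $W$ of at most $(2^e-1)n^2$ thresholds, and a $c^{h-e}q_j$-covering family of $W$-split chains of length $2^e$, such that every node $\nu'$ occurring in these chains satisfies $\nu\preceq\nu'\preceq\mu$.
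\end{lemma}

\begin{proof}
We use induction on $e$. For $e=0$, take $\mu=\nu$, $W=\emptyset$, and all chains consisting of one probe at $\nu$.

Suppose the statement holds for some $e<h$, and let $j+2^{e+1}\le N$. Put $j'=j+2^e$. The induction hypothesis at $\nu$ gives a node $\mu_1$ of depth $j'-1$, a set $W_1$, and a $c^{h-e}q_j$-covering family $\cA$. Apply Lemma~\ref{lem:trap} to $\cA$ in block $j'$, with $\ell=n^2$, $q=c^{h-e-1}q_j$, and the maps $\beta_{(a,b)}=\alpha_a$ indexed by $(a,b)\in[n]^2$. This is possible because $c=2^{n^2}$. We obtain a set $K$ with $|K|\le L_{j'}$. Let $\nu_2$ be the node formed by appending $K$ to $\mu_1$, and let $Z=Z_{j'}(K)$.

The induction hypothesis at $\nu_2$ gives a node $\mu$ of depth $j+2^{e+1}-1$, a set $W_2$, and a $c^{h-e}q_{j'}$-covering family $\cB$. Every label of a member of $\cB$ lies in $\Omega_{\nu_2}$, so its block with index $j'$ lies outside $K$. Partition $\cB$ according to the sequence of cells
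\[
\big(Z[\alpha_1(Q)],\dots,Z[\alpha_n(Q)]\big).
\]
By \eqref{eq:parameters}, the number of classes is at most
\[
2^{n|Z|}\le2^{2nT_{j'}L_{j'}}=q_{j'}/q_{j'-1}\le q_{j'}/q_j.
\]
By Lemma~\ref{lem:partition}, some class $\cB'$ is $c^{h-e}q_j$-covering.

Fix $Q^*\in\cB'$, and use the property of $K$ with the points $z_{(a,b)}=\alpha_b(Q^*)$. This gives a set $W_3\subseteq Z$ with $|W_3|\le n^2$ and a $c^{h-e-1}q_j$-covering family $\cA'\subseteq\cA$ such that
\[
\alpha_a(Q)\not\equiv_{W_3}\alpha_b(Q^*)\qquad\text{for all }Q\in\cA'\text{ and }a,b\in[n].
\]
Since $W_3\subseteq Z$, the same holds with any other member of $\cB'$ in place of $Q^*$.

Let $W=W_1\cup W_2\cup W_3$, so that $|W|\le(2^{e+1}-1)n^2$. Take all sequences consisting of a member of $\cA'$ followed by a member of $\cB'$. Each is a $W$-split chain of length $2^{e+1}$ whose nodes lie between $\nu$ and $\mu$. The core of such a chain is the intersection of the cores of its halves. As $\cA'$ and $\cB'$ are both $c^{h-e-1}q_j$-covering, so is the new family.
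\end{proof}

These lemmas give the first half of Theorem~\ref{thm:general}.

\begin{theorem}\label{thm:chi}
The graph $G$ satisfies $\chi(G)>k$.
\end{theorem}

\begin{proof}
Suppose $G$ has a proper $k$-colouring, and define the lists as in Section~\ref{sec:lists}. Apply Lemma~\ref{lem:build} at the root with $e=h$. We obtain a set $W$ with $|W|\le Nn^2=q_0$ and a $q_0$-covering family of $W$-split chains of length $N$. The core of some member of this family contains $W$, contrary to Lemma~\ref{lem:nosplit}.
\end{proof}

\section{Colouring Traceable Subgraphs of $G$}\label{sec:paths}

It remains to colour the subgraphs spanned by paths and, more generally, by connected subgraphs of bounded degree. We first show that the nodes visited by such a subgraph cannot forbid all of $\Omega$.

\begin{lemma}\label{lem:point}
Let $S$ be a connected subgraph of $G$ with maximum degree at most $\Delta$. There is a point $z\in\Omega$ such that $z\in\Omega_\nu$ for every vertex $(\nu,x)$ of $S$.
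\end{lemma}

\begin{proof}
For $0\le j\le N-1$, let $S_j$ be the subgraph of $S$ induced by the vertices $(\nu,x)$ with $|\nu|\ge j$, and let $a_j$ be its number of components. Then $a_0=1$.

Adjacent vertices have comparable nodes. So within one component of $S_j$, all nodes have the same first $j$ terms. In particular, such a component has at most $|X_j|$ vertices whose node has depth exactly $j$. Deleting them breaks it into at most $\Delta|X_j|$ components. By \eqref{eq:M}, it follows that $a_{j+1}\le M^{p_j+1}a_j$ for $j<N-1$. Hence, by \eqref{eq:parameters},
\[
a_j\le M^{T_j/2}\qquad\text{for all }j\in[N-1].
\]

At most $a_j$ different sets occur as the $j$th term of the node of a vertex of $S$. Their union has size at most
\[
L_ja_j<M^{1+T_j/2}\le M^{T_j}.
\]
For each $j\in[N-1]$, choose the block $z^j\in[M]^{T_j}$ outside this union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
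We have $\chi(G)>k$ by Theorem~\ref{thm:chi}. Let $S$ be a connected subgraph of maximum degree at most $\Delta$, and let $z$ be given by Lemma~\ref{lem:point}. Assign to each vertex $(\nu,x)$ of $S$ the residue
\[
\lfloor(2g+1)\,x(z)\rfloor\pmod{2g+1}.
\]
Suppose $(\nu,x)$ and $(\mu,y)$ are adjacent in $G[S]$, with $\nu\preceq\mu$. Since $z\in\Omega_\mu$, the difference $x(z)-y(z)$ lies, modulo $1$, in
\[
\Big[\frac12-\eta,\ \frac12+\eta\Big]=\Big[\frac{g}{2g+1},\ \frac{g+1}{2g+1}\Big].
\]
So the two residues differ by $g$ or by $g+1\equiv-g$. As $g$ is coprime to $2g+1$, joining the residues that differ by $\pm g$ produces a cycle of length $2g+1$. We have therefore defined a homomorphism from $G[S]$ to $C_{2g+1}$.
\end{proof}

A homomorphism to $C_3$ is a proper $3$-colouring, so taking $g=1$ and $\Delta=2$ proves Theorem~\ref{thm:main}.

\section{Future Work}\label{sec:future}

Our construction excludes short odd cycles, but it does not exclude short even ones.

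\begin{problem}
Are there graphs $G$ with $r(G)\le3$ whose girth and chromatic number are both arbitrarily large?
\end{problem}

A positive answer would extend Corollary~\ref{cor:H} to every graph $H$ containing a cycle. It would thus refute the conjecture of Cameron and Clow discussed before that corollary.

The graphs in this paper are extremely large, and we have not tried to optimize the constants. The bound of Randerath and Schiermeyer leaves room for much smaller examples.

\begin{problem}
How quickly does the maximum chromatic number of an $n$-vertex graph with $r(G)\le3$ tend to infinity? In particular, is it $o(\log n)$?
\end{problem}

Finally, the branch followed in Section~\ref{sec:global} is chosen in response to the whole colouring, so the proof gives no comparable lower bound on the fractional chromatic number.

\begin{problem}
Do the graphs $G$ with $r(G)\le3$ have bounded fractional chromatic number?
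\end{problem}

\end{document}
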